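\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6in,9in},centering]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\wn}{wn}
\def\cL{\mathcal L}
\def\bi{\mathbf i}
\def\vp{\varphi}

\begin{document}

\title{Every Peano continuum is a topological fractal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hata proved in 1985 that a connected attractor of finitely many weak contractions is locally connected, and asked about the converse. We prove the topological form of the converse, known as Hata's conjecture: every Peano continuum, with a suitable compatible metric, is the attractor of finitely many weak contractions. Earlier results required uncountably many local cut points or an open piece of a special kind.

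We also determine the least number of maps. It is three for the simple closed curve, and two for every other non-degenerate Peano continuum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A self-map $f$ of a compact metric space $(X,\rho)$ is a \emph{weak contraction} if $\rho(f(x),f(x'))<\rho(x,x')$ whenever $x\neq x'$. Hata~\cite{Hat85} extended Hutchinson's theory~\cite{Hut81} to such maps: finitely many weak contractions $f_1,\dots,f_m$ determine a unique non-empty compact set $K=\bigcup_i f_i(K)$, their \emph{attractor}. He showed that $K$ is connected exactly when the intersection graph of the sets $f_i(K)$, now called the \emph{Hata graph}, is connected. In that case $K$ is also locally connected, so it is a \emph{Peano continuum}. He then asked: \emph{does every Peano continuum arise in this way?}

For contractions with Lipschitz constant less than one, the answer is no. Kwieci\'nski~\cite{Kwi99} gave a counterexample with the Euclidean metric, and Banakh and Nowak~\cite{BN13} found a one-dimensional Peano continuum that is a counterexample for every compatible metric. This leads to the following notion; see~\cite{BKNNS15} for equivalent formulations.

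\begin{definition}
A compact metrizable space $X$ is a \emph{topological fractal} if there are a compatible metric on $X$ and weak contractions $f_1,\dots,f_m$ of $X$ with $X=\bigcup_i f_i(X)$. The least such $m$ is the \emph{witnessing number} $\wn(X)$.
\end{definition}

The assertion that every Peano continuum is a topological fractal is known as Hata's conjecture, and it has been confirmed for several classes. Recall that an arc $A\subset X$ is \emph{free} if the set $A^\circ$, obtained by deleting its endpoints, is open in $X$. Nowak and Szarek~\cite{NS14} treated the example of~\cite{BN13}, and Dumitru~\cite{Dum12} treated Peano continua containing a free arc. Nowak~\cite{Now21} replaced the free arc by a so-called self regenerating fractal with non-empty interior. Karasov\'a and Vejnar~\cite{KV} proved the conjecture for Peano continua with uncountably many local cut points. They also studied the witnessing number, bounding it by three in that case and by two when there are uncountably many cut points. To our knowledge, these are the strongest results so far.

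Our main results need no assumption on the local structure.

\begin{theorem}\label{thm:main}
Every Peano continuum is a topological fractal. Consequently, a continuum is a topological fractal if and only if it is locally connected.
\end{theorem}

\begin{theorem}\label{thm:number}
Let $X$ be a Peano continuum with more than one point. Then $\wn(X)=3$ if $X$ is a simple closed curve, and $\wn(X)=2$ otherwise.
\end{theorem}

\begin{example}
The Hilbert cube is the attractor of two weak contractions. An attractor of maps with Lipschitz constant less than one has finite Hausdorff dimension, so the word ``weak'' cannot be dropped here. Two maps also suffice for the Sierpi\'nski carpet, the Menger curve, and every compact connected manifold of dimension at least two.
\end{example}

We split Peano continua into two types. Say that $X$ has \emph{dense free arcs} if every non-empty open subset of $X$ contains a free arc. The following theorem is the heart of the paper.

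\begin{theorem}\label{thm:nondense}
If a Peano continuum $X$ with more than one point does not have dense free arcs, then $\wn(X)\leq2$.
\end{theorem}

\begin{proposition}\label{prop:dense}
If a Peano continuum $X$ has dense free arcs and is not a simple closed curve, then $\wn(X)\leq2$.
\end{proposition}

\begin{proposition}\label{prop:circle}
The witnessing number of a simple closed curve is $3$.
\end{proposition}

We believe that Proposition~\ref{prop:circle} is already contained in~\cite{KV}. We claim no novelty for it, and include a proof for completeness.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:number}]
A weak contraction of a compact space with more than one point decreases its diameter, so it is not onto. Hence $\wn(X)\geq2$, and Theorem~\ref{thm:number} follows from the three statements above. A singleton is trivially a topological fractal. This gives the first assertion of Theorem~\ref{thm:main}, and Hata's theorem gives the second.
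\end{proof}

We now describe the proof of Theorem~\ref{thm:nondense}. It has parallels in the work of Dai, Luo, Ruan, Wang and Xiao~\cite{DLRWX} on generalized Sierpi\'nski carpets. They detect cut points through cut vertices of the Hata graphs of cells. They also show that a point is not a cut point exactly when, at each level, the cells missing it can be joined through cells of a deeper level that still miss it \cite[Section~4.1]{DLRWX}.

We use none of their theorems, but both ideas have analogues in our construction. A continuum without local cut points still has families of pieces whose Hata graph has many cut vertices, and such vertices can do the work that cut points did in earlier proofs. We choose nested balls in $X$ so that the Hata graph of the shells between them is a tree, and we collapse $X$ onto a metric version $Y$ of this tree. The balls are placed so that each shell can be joined up without entering the balls two levels deeper. We then cover $X$ by two images of $Y$. Mapping nested shells to a tree, and the tree onto a large target, goes back to Kaufman~\cite{Kau79}.

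The difficulty is that two contracted copies of $Y$ must cover the tree itself and, in addition, infinitely many shells of unknown complexity. Two devices overcome it. First, we use the tree of \emph{sparse} binary words. Two shifted copies of this tree cover it and still leave a spare subtree near every vertex. Second, we let the total length of the edges beyond level $n$ tend to zero extremely slowly. Each spare subtree is then long enough to fill a shell.

Section~2 gives a criterion for being a topological fractal. Section~3 proves Theorem~\ref{thm:nondense}, and Section~4 proves Propositions~\ref{prop:dense} and~\ref{prop:circle}. In Section~5 we extend the maps to an ambient space.

\section{A factorization criterion}

For self-maps $f_1,\dots,f_m$ of a space and a word $\bi=i_1\cdots i_n$, write $f_{\bi}=f_{i_1}\circ\cdots\circ f_{i_n}$ and $|\bi|=n$. The empty word is denoted by $\vartheta$, and $f_\vartheta$ is the identity. We write $\#E$ for the cardinality of a set $E$.

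\begin{lemma}\label{lem:shrink}
If $h_1,\dots,h_m$ are weak contractions of a compact metric space $(Y,\rho)$, then $\max_{|\bi|=n}\diam h_{\bi}(Y)\to0$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Let $\omega(t)=\max\{\rho(h_i(y),h_i(y')):1\leq i\leq m,\ \rho(y,y')\leq t\}$. This function is non-decreasing. By compactness it is right-continuous, and $\omega(t)<t$ for $t>0$. So the iterates $\omega^n(\diam Y)$ decrease to a fixed point of $\omega$, which must be $0$. They bound the diameters in question.
\end{proof}

The proof also shows that on compact spaces our definition of a weak contraction agrees with Hata's, which is stated in terms of $\omega$. The change of metric in the next lemma is a known one; see~\cite{BKNNS15,MM15}.

\begin{lemma}\label{lem:factor}
Let $X$ and $Y$ be compact metric spaces. Let $\psi:X\to Y$ and $\vp_1,\dots,\vp_m:Y\to X$ be continuous, and suppose that each $\psi\circ\vp_i$ is a weak contraction of $Y$. Then the maps $f_i=\vp_i\circ\psi$ are weak contractions for some compatible metric on $X$. In particular, if $\psi$ is onto and $X=\bigcup_i\vp_i(Y)$, then $\wn(X)\leq m$.
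\end{lemma}
\begin{proof}
Let $d$ be the metric of $X$ and put $h_i=\psi\circ\vp_i$. Since $f_{i\bi}(X)\subset\vp_i(h_{\bi}(Y))$, Lemma~\ref{lem:shrink} and uniform continuity give $\max_{|\bi|=n}\diam f_{\bi}(X)\to0$. Define
\[
 \rho(x,x')=\sup_{\bi}\,(2-2^{-|\bi|})\,d(f_{\bi}(x),f_{\bi}(x')),
\]
where $\bi$ runs over all words, including $\vartheta$. The terms tend to zero uniformly as $|\bi|\to\infty$. So the supremum is attained and $\rho$ is continuous. As $\rho\geq d$, it is a compatible metric.

Let $x\neq x'$. If $f_i(x)=f_i(x')$, there is nothing to check. Otherwise, for some $\bi$,
\[
 0<\rho(f_i(x),f_i(x'))=(2-2^{-|\bi|})\,d(f_{\bi i}(x),f_{\bi i}(x'))<\rho(x,x'),
\]
because the word $\bi i$ has a strictly larger coefficient.
\end{proof}

Given a continuous map $\psi:X\to Y$ and a path $\gamma$ in $X$, let $|\gamma|_\psi$ be the length of $\psi\circ\gamma$.

\begin{lemma}\label{lem:param}
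If $|\gamma|_\psi<s$, then $\gamma$ can be reparametrized on $[0,s]$ so that $\psi\circ\gamma$ has Lipschitz constant less than $1$.
\end{lemma}
\begin{proof}
Let $\gamma$ be defined on $[0,1]$, and choose $\varepsilon>0$ with $|\gamma|_\psi+\varepsilon<s$. Use the continuous, strictly increasing function $t\mapsto\big|\gamma|_{[0,t]}\big|_\psi+\varepsilon t$ as a new parameter. Then $\psi\circ\gamma$ is $1$-Lipschitz on $[0,|\gamma|_\psi+\varepsilon]$. Stretch this interval linearly to $[0,s]$.
\end{proof}

\section{Peano continua without dense free arcs}

Throughout this section, $X$ is a Peano continuum with more than one point, and $U\subset X$ is a non-empty open set containing no free arc. By the theorem of Bing and Moise~\cite{Bin49,Moi49}, every Peano continuum has a compatible geodesic metric. Fix such a metric $d$ on $X$, and write $B(x,r)$ and $\overline B(x,r)$ for its open and closed balls.

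We use the hypothesis only in the following form:
\begin{equation}\label{eq:nowhere}
 \text{a finite union of arcs and points contains no non-empty open subset of $U$.}
\end{equation}
Indeed, an arc containing such a subset would contain a free arc lying in $U$, and a finite union of closed nowhere dense subsets of $U$ is nowhere dense.

\subsection{Sparse words}

Call a binary word $v=v_1\cdots v_n$ \emph{sparse} if $q\geq2p$ whenever $p<q$ and $v_p=v_q=1$. Let $\cL$ be the set of sparse words, including $\vartheta$. For $v\neq\vartheta$, let $v^-$ be $v$ without its last letter. If $v\in\cL$, we call $v$ a \emph{child} of $v^-$.

For $u\in\cL$ with $|u|=n$, let $z(u)$ be the word of length $4n+3$ that begins with $u$, has the letter $1$ in positions $2n+2$ and $4n+3$, and has $0$ in the remaining positions after $u$. The map $u\mapsto z(u)$ is injective.

\begin{lemma}\label{lem:words}
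\begin{enumerate}
\item Prefixes of sparse words are sparse. If $v\in\cL$, then $v0\in\cL$.
\item A sparse word of length $a$ has at least $b-2a$ sparse extensions of length $b>a$.
\item Let $u\in\cL$ and write $z(u)=iw$ with $i\in\{0,1\}$. Then $w\in\cL$ and $iw^-\in\cL$, but $iw\notin\cL$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is clear. For (2), append zeros and a single $1$ in any position $p$ with $2a<p\leq b$.

For (3), the word $z(u)$ is not sparse because $4n+3<2(2n+2)$, while $z(u)^-$ is sparse because $2n+2\geq2n$. Deleting the first letter preserves every inequality $q\geq2p$, since then $q-1\geq2(p-1)$. It moves the last two ones to positions $2n+1$ and $4n+2=2(2n+1)$. So $w$ is sparse.
\end{proof}

\subsection{Shells and their Hata graph}

We shall choose a center $c_v\in U$ and a radius $r_v>0$ for every $v\in\cL$. Write
\[
 B_v=B(c_v,r_v),\qquad C_v=B(c_v,r_v/2),\qquad D_v=\overline B(c_v,2r_v).
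\]
The \emph{shells} are the compact sets
\[
 S_\vartheta=X\setminus(B_0\cup B_1),\qquad
 S_u=\overline B(c_u,r_u)\setminus\bigcup_{v\text{ child of }u}B_v\quad(u\neq\vartheta).
\]
Put $\delta_u=\frac12\min\{r_v:v\text{ is a child of }u\}$. A subset of $S_u$ is \emph{$\delta$-dense} if every point of $S_u$ is at distance at most $\delta$ from it.

\begin{lemma}\label{lem:balls}
One can choose the centers and radii, together with
\begin{itemize}
\item a geodesic $\gamma_v$ from $c_{v^-}$ to $c_v$, for each $v\in\cL\setminus\{\vartheta\}$, and
\item a finite $\delta_u$-dense set $N_{u,0}\subset S_u$ and a geodesic from $c_u$ to each of its points, called a \emph{spoke} of $u$, for each $u\in\cL$,
\end{itemize}
so that the following hold.
\begin{enumerate}
\item[(B1)] If $v$ is a child of $u$, then $r_v\leq r_u/2$ and $D_v\cup\gamma_v\subset C_u$.
\item[(B2)] If $v,v'$ are distinct children of $u$, then $D_v\cap(D_{v'}\cup\gamma_{v'})=\varnothing$.
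\item[(B3)] Let $G_n$ be the union of $\{c_\vartheta\}$, the geodesics $\gamma_w$ with $1\leq|w|\leq n$, and the spokes of all words of length at most $n-1$. Then $D_v\cap G_n=\varnothing$ whenever $|v|>n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $c_\vartheta$ and $r_\vartheta$ with $B_\vartheta\subset U$. Suppose that the balls and the geodesics $\gamma_v$ have been chosen up to length $n$, and the spokes up to length $n-1$. Then $G_n$ is a finite union of arcs and points.

Let $|u|=n$; note that $c_u\in G_n$. By~\eqref{eq:nowhere}, choose $c_{u0}\in C_u\setminus G_n$, and choose a geodesic $\gamma_{u0}$. If $u1\in\cL$, use~\eqref{eq:nowhere} again to choose
\[
 c_{u1}\notin G_n\cup\gamma_{u0}\quad\text{with}\quad d(c_u,c_{u1})<d(c_u,c_{u0}),
\]
and choose a geodesic $\gamma_{u1}$. It is too short to contain $c_{u0}$. Both geodesics lie in $C_u$.

If the radii of the children are small enough, then (B1) and (B2) hold and the new balls $D_v$ miss the closed set $G_n$. All later balls lie inside these, which gives (B3). Now $S_u$ and $\delta_u$ are determined, and we choose $N_{u,0}$ and the spokes of $u$ arbitrarily.
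\end{proof}

By (B3), $c_u\in S_u$, so $N_{u,0}\neq\varnothing$. By (B1) and (B2), $D_v\cap D_{v'}=\varnothing$ when neither word is a prefix of the other. Two distinct shells therefore meet only when one index is a child of the other, and then they do meet, since $X$ is connected. So the Hata graph of the shells is the tree $\cL$. We next realize this tree as an image of $X$.

Let $\lambda_0>\lambda_1>\cdots>0$ be a summable sequence, to be fixed in Subsection~3.3. In the space $\ell^1(\cL\setminus\{\vartheta\})$, with standard basis $(\mathbf e_v)$, put
\[
 y_\vartheta=0,\qquad y_v=y_{v^-}+\lambda_{|v|}\mathbf e_v.
\]
We call $y_v$ a \emph{vertex}, and the segment $I_v=[y_{v^-},y_v]$ an \emph{edge}, of \emph{level} $|v|$. Let $Y$ be the closure of the union of all edges. It is a compact metric tree: the distance between two points is the length of the unique arc joining them. For $w\neq\vartheta$, let $T_w$ be the union of the edges $I_v$ such that $w$ is a prefix of $v$. It is attached to the rest of the tree at $y_{w^-}$.

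For $v\neq\vartheta$, define
\[
 \theta_v(x)=\min\Big\{1,\max\Big\{0,\,2-\frac{2d(x,c_v)}{r_v}\Big\}\Big\},
 \qquad\text{and let}\qquad
 \psi(x)=\sum_{v\neq\vartheta}\lambda_{|v|}\theta_v(x)\,\mathbf e_v .
\]
The function $\theta_v$ is $(2/r_v)$-Lipschitz, equals $1$ on $C_v$, and vanishes outside $B_v$.

\begin{lemma}\label{lem:psi}
The map $\psi$ is a continuous surjection of $X$ onto $Y$, and $|\gamma_v|_\psi=\lambda_{|v|}$ for all $v\neq\vartheta$.
\end{lemma}
\begin{proof}
At each point, at most one $\theta_v$ of each level is non-zero. So the series converges uniformly. If $\theta_v(x)>0$, then $\theta_w(x)=1$ for every non-empty proper prefix $w$ of $v$, by (B1). Hence $\psi(x)\in Y$.

Consider the functions $\theta_w$ along $\gamma_v$. If $w$ is a proper prefix of $v$, then $\theta_w=1$. If $|w|>|v|$, then $\theta_w=0$ by (B3). If $|w|\leq|v|$ and $w$ is not a prefix of $v$, then $\theta_w=0$ by (B1) and (B2). Finally, $\gamma_v$ is a geodesic that starts outside $B_v$ and ends at $c_v$, so $\theta_v$ increases monotonically from $0$ to $1$.

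Thus $\psi\circ\gamma_v$ runs monotonically through $I_v$. The compact set $\psi(X)$ contains all edges, so it equals $Y$.
\end{proof}

For $u\in\cL$, extend $N_{u,0}$ to an increasing sequence of finite sets $N_{u,k}\subset S_u$, $k\geq0$, with $N_{u,k}$ being $4^{-k}\delta_u$-dense. Also put $N_{u,-1}=\{c_{z(u)^-}\}$. These sets do not depend on $(\lambda_n)$.

For $k\geq0$ and $x\in N_{u,k}$, we define a \emph{predecessor} of $x$ in $N_{u,k-1}$ and a path $\beta_{u,k,x}$ from that predecessor to $x$.
\begin{itemize}
\item If $k=0$, the predecessor is $c_{z(u)^-}$. The path runs backwards along the geodesics $\gamma_v$ from $c_{z(u)^-}$ to $c_u$, and then follows the spoke from $c_u$ to $x$.
\item If $k\geq1$, the predecessor is a point of $N_{u,k-1}$ nearest to $x$, and the path is a geodesic. Its length is at most $4^{1-k}\delta_u$.
\end{itemize}
Every point of $N_{u,k-1}$ is the predecessor of some point of $N_{u,k}$; for $k\geq1$, it is its own predecessor.

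The point of the next lemma is that its constant does not depend on the geometry of the shell.

\begin{lemma}\label{lem:paths}
Let $u\in\cL$, $n=|u|$, $k\geq0$ and $x\in N_{u,k}$. Then
\[
 |\beta_{u,k,x}|_\psi\leq(3n+14)\,4^{-k}\lambda_n .
\]
If $u\neq\vartheta$, the path $\beta_{u,k,x}$ lies in $D_u$.
\end{lemma}
\begin{proof}
Let $u\neq\vartheta$. The backward part of a path lies in $C_u$, a spoke lies in $\overline B(c_u,r_u)$, and a path with $k\geq1$ stays within distance $\delta_u\leq r_u$ of $S_u$. This proves the last assertion.

Now let $u$ be arbitrary, and let $\beta$ be either a spoke of $u$ or a path $\beta_{u,k,x}$ with $k\geq1$. We claim that $\beta$ misses $B_w$ whenever $u$ is a prefix of $w$ and $|w|\geq n+2$. For a spoke this is (B3). In the other case, $\beta$ stays at distance at least $r_v-\delta_u\geq r_v/2$ from $c_v$ for each child $v$ of $u$. So it misses $C_v$, and the claim follows from (B1).

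If $u\neq\vartheta$, then on $D_u$ we have $\theta_w=1$ for proper prefixes $w$ of $u$, and $\theta_w=0$ when neither of $u,w$ is a prefix of the other. Hence, for every $u$, the function $\theta_w$ can vary along $\beta$ only if $w$ is $u$ or a child of $u$. There are at most three such functions, and each has coefficient at most $\lambda_n$ in $\psi$.

If $k\geq1$, each of them has variation at most $(2/r_w)\,4^{1-k}\delta_u\leq4^{1-k}$ along $\beta$. So $|\beta|_\psi\leq12\cdot4^{-k}\lambda_n$, as required.

Along any geodesic, $\theta_w$ has variation at most $4$. Indeed, it vanishes outside the segment between the first and last points of the geodesic in $\overline B(c_w,r_w)$, and that segment has length at most $2r_w$. So a spoke contributes at most $12\lambda_n$. By Lemma~\ref{lem:psi}, the backward part contributes $\lambda_{n+1}+\dots+\lambda_{4n+2}\leq(3n+2)\lambda_n$. This settles the case $k=0$.
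\end{proof}

\subsection{The edge lengths}

Since $\sum_n(3n+14)^{-1}=\infty$, we can inductively choose integers $0=m_0<m_1<\cdots$ with the following properties.
\begin{enumerate}
\item[(M1)] The sums $\Lambda_q=\sum_{m_q\leq n<m_{q+1}}(3n+14)^{-1}$ satisfy $9\leq\Lambda_0\leq\Lambda_1\leq\cdots$.
\item[(M2)] $m_{q+1}\geq4m_q+\#N_{u,k}$ whenever $|u|<m_q$ and $0\leq k\leq q$.
\end{enumerate}
For each $q$, (M2) consists of finitely many conditions. Call the set of integers in $[m_q,m_{q+1})$ the \emph{$q$-th block}, and put
\[
 \lambda_n=\frac{2^{-q}}{(3n+14)\Lambda_q}\qquad\text{for $n$ in the $q$-th block.}
\]
This sequence is strictly decreasing. Its sum over the $q$-th block is $2^{-q}$, so it is summable. By Lemma~\ref{lem:paths} and (M1), if $|u|$ lies in the $j$-th block, then
\begin{equation}\label{eq:budget}
 |\beta_{u,k,x}|_\psi\leq\tfrac19\,2^{-j}4^{-k}<2^{-(j+3+2k)}.
\end{equation}

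\begin{lemma}\label{lem:fill}
Let $u\in\cL$ and write $z(u)=iw$. There is a map $g_u:T_w\to X$, continuous on every edge, with the following properties.
\begin{enumerate}
\item $g_u(y_{w^-})=c_{iw^-}$.
\item On every edge, $\psi\circ g_u$ has Lipschitz constant less than $1$.
\item The image of $g_u$ contains $\bigcup_{k\geq0}N_{u,k}$. It lies in $D_u$ if $u\neq\vartheta$.
\item $\diam g_u(T_v)\to0$ as $|v|\to\infty$, uniformly over the sparse extensions $v$ of $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n=|u|$ lie in the $j$-th block. Then $|w|=4n+2<4m_{j+1}\leq m_{j+2}$. On the edges of $T_w$ of level less than $m_{j+2}$, let $g_u$ be constant, equal to $c_{iw^-}=c_{z(u)^-}$.

We continue by induction on $k\geq0$, using two blocks in each step. Put $q=j+2+2k$. Suppose that $g_u$ is defined on all edges of level less than $m_q$, and maps the vertices of $T_w$ of level $m_q-1$ onto $N_{u,k-1}$. This holds for $k=0$. Let $y$ be one of these vertices.

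\emph{Branching.} On all edges that descend from $y$ and have level in the $q$-th block, let $g_u$ be constant, equal to $g_u(y)$. By Lemma~\ref{lem:words}(2) and (M2), the number of descendants of $y$ of level $m_{q+1}-1$ is at least
\[
 (m_{q+1}-1)-2(m_q-1)\geq\#N_{u,k}.
\]
So we may choose a surjection $y'\mapsto x(y')$ from these descendants onto the set of points of $N_{u,k}$ whose predecessor is $g_u(y)$.

\emph{Travelling.} Let $y'$ be one of these descendants. Every descending arc from $y'$ through the $(q+1)$-st block has length $2^{-q-1}=2^{-(j+3+2k)}$. By~\eqref{eq:budget} and Lemma~\ref{lem:param}, we can parametrize $\beta=\beta_{u,k,x(y')}$ on $[0,2^{-q-1}]$ so that $\psi\circ\beta$ has Lipschitz constant less than $1$. Send every point of these arcs at distance $t$ from $y'$ to $\beta(t)$.

Doing this for all $y$ and $y'$, we map the vertices of level $m_{q+2}-1$ onto $N_{u,k}$. This completes the induction.

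Properties (1) and (2) hold by construction, and (3) follows from Lemma~\ref{lem:paths}. For (4), consider a vertex reached at the end of step $k$. The image of everything descending from it stays within distance $\sum_{k'>k}4^{1-k'}\delta_u$ of the image of that vertex, and this bound tends to $0$ as $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nondense}}

Fix $i\in\{0,1\}$. Call $w\in\cL$ \emph{regular} if $iw\in\cL$. Call it \emph{spare} if it is not regular but $w^-$ is. The empty word is regular, prefixes of regular words are regular, and every other word of $\cL$ has exactly one spare prefix. We define $\vp_i$ on the union of all edges by three rules.
\begin{enumerate}
\item[(a)] If $w\neq\vartheta$ is regular, then $\vp_i$ maps $I_w$ along $\gamma_{iw}$, from $c_{iw^-}$ to $c_{iw}$. Since $|\gamma_{iw}|_\psi=\lambda_{|w|+1}<\lambda_{|w|}$, Lemma~\ref{lem:param} lets us do this so that $\psi\circ\vp_i$ has Lipschitz constant less than $1$ on $I_w$.
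\item[(b)] If $w$ is spare and $iw=z(u)$ for some (necessarily unique) $u\in\cL$, then $\vp_i=g_u$ on $T_w$.
\item[(c)] If $w$ is any other spare word, then $\vp_i$ is constant on $T_w$, equal to $c_{iw^-}$.
\end{enumerate}
These rules agree at common vertices. By Lemma~\ref{lem:words}(3), every $g_u$ is used in one of $\vp_0,\vp_1$.

\begin{lemma}\label{lem:cont}
The map $\vp_i$ extends continuously to $Y$, and $\psi\circ\vp_i$ is a weak contraction of $Y$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:small}
 \max_{w\in\cL,\ |w|=m}\diam\vp_i(T_w)\to0\qquad(m\to\infty).
\end{equation}
Given $\varepsilon>0$, use (B1) to choose $M\geq1$ with $\diam D_v<\varepsilon$ for all $v$ of length $M$. Let $|w|\geq4M+2$.

\textbf{Case 1}. The word $w$ has a spare prefix of length at most $4M+1$. There are only finitely many such spare words. By rule (c) and Lemma~\ref{lem:fill}(4), we have $\diam\vp_i(T_w)<\varepsilon$ for all sufficiently long $w$ of this kind.

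\textbf{Case 2}. The prefix of $w$ of length $4M+1$ is regular. Let $v\in\cL$ be the prefix of $iw$ of length $M$. We claim that $\vp_i(T_w)\subset D_v$.

An edge of $T_w$ covered by rule (a) is mapped into $D_v$ by (B1). Any other edge of $T_w$ lies in $T_{w'}$ for a spare word $w'$ such that $|w'|\geq4M+2$ and $v$ is a prefix of $iw'$. Under rule (c), its image is a center lying in $D_v$. Under rule (b), we have $iw'=z(u)$ with $4|u|+2=|w'|$. Then $|u|\geq M$, so $v$ is a prefix of $u$, and the image lies in $D_u\subset D_v$. This proves the claim and~\eqref{eq:small}.

Let $\pi_m$ be the coordinate projection of $Y$ onto the finite tree formed by the edges of level at most $m$. The maps $\vp_i\circ\pi_m$ are continuous on $Y$. By~\eqref{eq:small} they form a uniformly Cauchy sequence, and their limit is the desired extension.

Put $h=\psi\circ\vp_i$. On every edge, $h$ has Lipschitz constant less than $1$. Let $y\neq y'$ be points of $Y$. There is a non-degenerate subarc $J$ of a single edge that lies in the arc from $\pi_m(y)$ to $\pi_m(y')$ for all large $m$. Let $\kappa<1$ be the Lipschitz constant of $h$ on $J$. Summing along that arc gives
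\[
 \|h(\pi_m(y))-h(\pi_m(y'))\|\leq\|\pi_m(y)-\pi_m(y')\|-(1-\kappa)\diam J .
\]
Letting $m\to\infty$, we get $\|h(y)-h(y')\|<\|y-y'\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nondense}]
The set $K=\vp_0(Y)\cup\vp_1(Y)$ is compact. By Lemma~\ref{lem:fill}(3), it contains a dense subset of every shell. So it contains every shell, and in particular every center.

If $x\in X$ lies in no shell, then $x\in B_0\cup B_1$. Moreover, whenever $x\in B_u$, it lies in $B_v$ for some child $v$ of $u$. The radii tend to zero, so $x$ is a limit of centers and $x\in K$.

Thus $K=X$. By Lemmas~\ref{lem:psi}, \ref{lem:cont} and~\ref{lem:factor}, $\wn(X)\leq2$.
\end{proof}

\section{Peano continua with dense free arcs}

We use the classical facts that a Peano continuum is arcwise connected and is a continuous image of $[0,1]$; see~\cite[Chapter~VIII]{Nad92}. In particular, it can be filled by a path with prescribed endpoints.

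Call a free arc \emph{inner} if it lies in $E^\circ$ for some larger free arc $E$. Every free arc contains an inner one. Let $A$ be an inner free arc of a Peano continuum $X$, with endpoints $a$ and $b$. Then $X\setminus A^\circ$ is compact and locally connected. Each of its components contains $a$ or $b$, since otherwise it would be open and closed in $X$. So $X\setminus A^\circ$ consists of one or two Peano continua.

\subsection{Two maps}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
There are two cases.

\textbf{Case 1}. For some inner free arc $A$, the set $X\setminus A^\circ$ has two components $R_0$ and $R_1$. (This case is also covered by~\cite{KV}.) Identify $A$ with $Y=[0,1]$ so that $i\in R_i$ for $i=0,1$. Let $\psi:X\to Y$ be the identity on $A$ and equal to $i$ on $R_i$.

Let $\vp_i$ be a path that fills $R_i$ and then runs along $A$ to its midpoint. Then $|\vp_i|_\psi=\frac12<1$, and the two paths cover $X$. Lemmas~\ref{lem:param} and~\ref{lem:factor} give $\wn(X)\leq2$.

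\textbf{Case 2}. For every inner free arc $A$, the set $X\setminus A^\circ$ is connected. Fix such an arc $A$, with endpoints $a$ and $b$, and choose an arc $J\subset X\setminus A^\circ$ from $a$ to $b$. The simple closed curve $A\cup J$ is not all of $X$. Its complement therefore contains an inner free arc $A'$.

Now $A$ is an inner free arc of the Peano continuum $X\setminus(A')^\circ$. Each component of $R=X\setminus(A^\circ\cup(A')^\circ)$ contains $a$ or $b$, and $J\subset R$. So $R$ is a Peano continuum.

Identify $A$ with $[0,8]$ and $A'$ with $[0,4]$. Let $\psi:X\to Y=X/R$ be the quotient map. Then $Y$ is a figure eight, and we give it the path metric in which its loops have lengths $8$ and $4$. Fix a point $r\in R$, and let $\vp_0$ send the vertex of $Y$ to $r$.
\begin{itemize}
\item On the long loop, $\vp_0$ is a closed path at $r$ that fills $R$, crosses $A'$ once, and runs along $[0,1]\subset A$ and back. Its $\psi$-length is $4+2<8$.
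\item On the short loop, $\vp_0$ is a closed path at $r$ that leaves $R$ only to run along $[\frac{13}2,8]\subset A$ and back. Its $\psi$-length is $3<4$.
\end{itemize}
By Lemma~\ref{lem:param}, we can arrange that $\psi\circ\vp_0$ has Lipschitz constant less than $1$.

Next, take the distance to the vertex on the long loop, and minus that distance on the short loop. This is a $1$-Lipschitz map of $Y$ onto $[-2,4]$. Compose it with an affine map of ratio $\frac{11}{12}$ onto $[1,\frac{13}2]\subset A$, and call the result $\vp_1$. Then $\psi\circ\vp_1$ is $\frac{11}{12}$-Lipschitz, and $\vp_0(Y)\cup\vp_1(Y)=X$. Lemma~\ref{lem:factor} applies.
\end{proof}

\subsection{The simple closed curve}

The upper bound comes from a version of the free arc construction of~\cite{Dum12}.

\begin{lemma}\label{lem:three}
Let $A$ be an inner free arc of a Peano continuum $X$ such that $X\setminus A^\circ$ is connected. Then the hypotheses of Lemma~\ref{lem:factor} can be met with $Y=[0,1]$, with $\psi$ onto, and with three maps $\vp_i$ whose images cover $X$.
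\end{lemma}
\begin{proof}
Identify $A$ with $[0,2]$. Put $\psi(t)=1-|1-t|$ on $A$, and $\psi=0$ elsewhere. The first path runs from $\frac13$ to $0$, fills $X\setminus A^\circ$, and then runs from $2$ to $\frac53$. The other two run along $[\frac13,1]$ and $[1,\frac53]$. Each has $\psi$-length $\frac23<1$, so Lemma~\ref{lem:param} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:circle}]
Let $S$ be a simple closed curve. Lemma~\ref{lem:three} gives $\wn(S)\leq3$. Suppose that $S=f_0(S)\cup f_1(S)$, where $f_0,f_1$ are weak contractions for some compatible metric. In this proof, single points count as arcs.

Neither map is onto, so both sets $A_i=f_i(S)$ are non-degenerate arcs. Choose points $p_i,q_i$ that $f_i$ sends to the two endpoints of $A_i$. They divide $S$ into two arcs, the \emph{$i$-branches}, and $f_i$ maps each branch onto $A_i$.

If $J$ is an arc or $J=S$, let $L_n(J)$ be the least number of arcs of diameter at most $1/n$ whose union contains $J$. Then $L_n(S)\to\infty$. Define $\nu(J)$ as the limit of $L_n(J)/L_n(S)$ along a fixed free ultrafilter. The function $\nu$ is monotone and finitely subadditive, vanishes on points, and satisfies $\nu(S)=1$ and $\nu(f_i(J))\leq\nu(J)$.

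It is also additive when $J$ is subdivided into arcs $J_1,\dots,J_k$. Indeed, in a cover of least cardinality no point lies in three arcs. An arc that meets two of the $J_s$ contains an endpoint of one of them. So $\sum_sL_n(J_s)-L_n(J)$ is bounded independently of $n$.

Each $i$-branch $B$ satisfies $\nu(B)\geq\nu(A_i)$, so $\nu(A_i)\leq\frac12$. Since $\nu(A_0)+\nu(A_1)\geq1$, the function $\nu$ equals $\frac12$ on $A_0$, on $A_1$ and on every branch. If an $i$-branch is subdivided into arcs $J',J,J''$, then
\[
 \tfrac12=\nu(A_i)\leq\nu(J')+\nu(f_i(J))+\nu(J'')=\tfrac12-\nu(J)+\nu(f_i(J)).
\]
Hence
\begin{equation}\label{eq:tight}
 \nu(f_i(J))=\nu(J)\quad\text{for every arc $J$ contained in an $i$-branch.}
\end{equation}
Every arc is a union of at most three such arcs. So $\nu(f_{\bi}(S))>0$ for every word $\bi$, by induction. The sets $f_{\bi}(S)$ with $|\bi|=n$ cover $S$, and by Lemma~\ref{lem:shrink} they are small for large $n$. Thus every non-degenerate arc contains one of them and has positive $\nu$.

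The arcs $J_n=f_0^n(S)$, $n\geq1$, are non-degenerate and strictly decreasing. Therefore $\nu(J_{n+1})<\nu(J_n)$ for all $n$. They shrink to the fixed point $x$ of $f_0$.

If $x\notin\{p_0,q_0\}$, then $J_n$ lies in a $0$-branch for large $n$. If $x\in\{p_0,q_0\}$, then $x=f_0(x)$ is an endpoint of $J_1=A_0$, and hence of every $J_n$. Again $J_n$ lies in a $0$-branch for large $n$. In both cases~\eqref{eq:tight} gives $\nu(J_{n+1})=\nu(J_n)$, a contradiction.
\end{proof}

\section{Further remarks}

Attractors are usually considered inside an ambient space. Our construction is compatible with any given embedding.

\begin{proposition}
Let $X$ be a Peano continuum contained in a compact metrizable space $Z$. Then $Z$ has a compatible metric for which $X$ is the attractor of at most three weak contractions of $Z$. Two suffice if $X$ does not have dense free arcs.
\end{proposition}
\begin{proof}
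We may assume that $X$ has more than one point. If $X$ does not have dense free arcs, take $\psi$ and the maps $\vp_i$ from Section~3. Otherwise take them from Case~1 of Subsection~4.1 or from Lemma~\ref{lem:three}.

In each case $Y$ is a dendrite, and dendrites are absolute retracts for metrizable spaces~\cite{Bor67}. So $\psi$ extends to a continuous map $Z\to Y$. The compositions $\psi\circ\vp_i$ are unchanged. By Lemma~\ref{lem:factor}, the maps $f_i=\vp_i\circ\psi$ are weak contractions of $Z$ for a suitable metric, and $\bigcup_if_i(X)=\bigcup_i\vp_i(Y)=X$.
\end{proof}

\begin{remark}
The proof gives no rate at which the sets $f_{\bi}(X)$ shrink, because the blocks in Subsection~3.3 depend on the sizes of the sets $N_{u,k}$. The ambient metric above is also not prescribed. We make no claim about weak contractions for a metric fixed in advance.
\end{remark}

\begin{thebibliography}{99}

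\bibitem{BKNNS15} T. Banakh, W. Kubi\'s, N. Novosad, M. Nowak and F. Strobin, \emph{Contractive function systems, their attractors and metrization}, Topol. Methods Nonlinear Anal. \textbf{46} (2015), 1029--1066.

\bibitem{BN13} T. Banakh and M. Nowak, \emph{A 1-dimensional Peano continuum which is not an IFS attractor}, Proc. Amer. Math. Soc. \textbf{141} (2013), 931--935.

\bibitem{Bin49} R. H. Bing, \emph{Partitioning a set}, Bull. Amer. Math. Soc. \textbf{55} (1949), 1101--1110.

\bibitem{Bor67} K. Borsuk, \emph{Theory of retracts}, Monografie Matematyczne 44, PWN, Warsaw, 1967.

\bibitem{DLRWX} X.-R. Dai, J. Luo, H.-J. Ruan, Y. Wang and J.-C. Xiao, \emph{Connectedness and local cut points of generalized Sierpi\'nski carpets}, arXiv:2111.00889.

\bibitem{Dum12} D. Dumitru, \emph{Attractors of topological iterated function system}, Ann. Spiru Haret Univ. Math.-Inform. Ser. \textbf{8} (2012).

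\bibitem{Hat85} M. Hata, \emph{On the structure of self-similar sets}, Japan J. Appl. Math. \textbf{2} (1985), 381--414.

\bibitem{Hut81} J. E. Hutchinson, \emph{Fractals and self-similarity}, Indiana Univ. Math. J. \textbf{30} (1981), 713--747.

\bibitem{KV} K. Karasov\'a and B. Vejnar, \emph{Topological fractals revisited}, arXiv preprint, 2022.

\bibitem{Kau79} R. Kaufman, \emph{A singular map of a cube onto a square}, J. Differential Geom. \textbf{14} (1979), 593--594.

\bibitem{Kwi99} M. Kwieci\'nski, \emph{A locally connected continuum which is not an IFS attractor}, Bull. Polish Acad. Sci. Math. \textbf{47} (1999), 127--132.

\bibitem{MM15} R. Miculescu and A. Mihail, \emph{On a question of A. Kameyama concerning self-similar metrics}, J. Math. Anal. Appl. \textbf{422} (2015), 265--271.

\bibitem{Moi49} E. E. Moise, \emph{Grille decomposition and convexification theorems for compact metric locally connected continua}, Bull. Amer. Math. Soc. \textbf{55} (1949), 1111--1121.

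\bibitem{Nad92} S. B. Nadler, Jr., \emph{Continuum theory: an introduction}, Marcel Dekker, New York, 1992.

\bibitem{Now21} M. Nowak, \emph{Peano continua with self regenerating fractals}, Topology Appl. \textbf{300} (2021).

\bibitem{NS14} M. Nowak and T. Szarek, \emph{The shark teeth is a topological IFS-attractor}, Sib. Math. J. \textbf{55} (2014), 296--300.

\end{thebibliography}

\end{document}
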